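# The Calderón problem with data on disjoint sets: uniqueness when the sets touch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet-to-Neumann map at one frequency, with inputs on one boundary set and observations on another. We prove that, in dimension at least three, it determines a smooth metric and a smooth potential up to the natural gauges as soon as the two sets touch. The sets may be disjoint and arbitrarily small, and the geometry is arbitrary. We also show that on the Euclidean ball uniqueness fails for two spherical caps separated by any positive gap.

## 1. Introduction

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$ with nonempty boundary. For a smooth metric $g$ and a real potential $V\in C^\infty(M)$, put $P=-\Delta_g+V$. We always assume that $0$ is not a Dirichlet eigenvalue of $P$. A frequency $\lambda\in\mathbb R$ is included by replacing $V$ with $V-\lambda$.

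Fix a smooth positive density $\sigma$ on $\partial M$ and define the current $\mathcal Nu$ by $\mathcal Nu\,\sigma=\partial_\nu u\,dS_g$. The Dirichlet-to-Neumann (DN) map is $\Lambda f=\mathcal Nu^f$, where $Pu^f=0$ and $u^f|_{\partial M}=f$. This is the usual weak definition. Given nonempty open sets $\Gamma_D,\Gamma_N\subset\partial M$, the *data* are
$$\Lambda f|_{\Gamma_N},\qquad f\in C_c^\infty(\Gamma_D).$$

For $n\ge3$ and a smooth function $c>0$, put
$$g^c=c^{4/(n-2)}g,\qquad V^c=c^{-(n+2)/(n-2)}Pc .$$
The solutions for $(g^c,V^c)$ are the functions $u/c$ with $Pu=0$, and the DN map is
$$f\mapsto c\Lambda(cf)-c(\mathcal Nc)f. \tag{1.1}$$

### Previous results

Daudé, Kamran and Nicoleau [5] ask whether the data determine the metric, a conformal factor, or the potential (their questions Q1–Q3), and give counterexamples on cylinders. In [6] they identify the gauge (1.1) as one source of nonuniqueness and ask for uniqueness modulo this gauge. Their counterexamples to the corrected question have $\Gamma_D$ and $\Gamma_N$ in different boundary components. Kenig and Salo [13] list uniqueness of the potential on Euclidean domains, for arbitrary disjoint sets, as an open problem.

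The known positive results for disjoint sets at one frequency need special configurations. Imanuvilov, Uhlmann and Yamamoto [11] treat interlacing arcs in the plane. Kenig and Salo [12] treat the front and back faces of a limiting Carleman weight. With *all* frequencies, Lassas and Oksanen [15] prove uniqueness when the closures of the sets meet. See Ylinen [21] for recent work on that problem.

For $\Gamma_D=\Gamma_N$ and $n\ge3$, an OpenAI preprint [17] recovers a smooth metric when $V=0$, and [18] adds a unitary connection. Chen, Jiang, Liu and Tao [4] recover a smooth potential from the DN map when the metric is known. Cârstea, Liimatainen, Lin and Trad [3] recover the metric and potential together when both are analytic.

### New results

We say that $\Gamma_D$ and $\Gamma_N$ are **in contact** if there is a point $p\in\overline{\Gamma_D}\cap\overline{\Gamma_N}$ such that one of the two sets contains an open truncated cone with vertex $p$, in some chart of $\partial M$. For $n=2$, a cone is an interval with endpoint $p$. If one set has Lipschitz boundary, contact simply means that the closures meet.

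**Theorem 1.** *Let $n\ge3$ and let $\Gamma_D,\Gamma_N$ be in contact. Two pairs $(g_1,V_1)$ and $(g_2,V_2)$ have the same data if and only if there are a diffeomorphism $\Phi$ of $M$ and a positive $c\in C^\infty(M)$ such that*
$$\Phi^*g_2=g_1^c,\qquad \Phi^*V_2=V_1^c, \tag{1.2}$$
*with $\Phi=\mathrm{id}$ and $c=1$ on $\Gamma_D\cup\Gamma_N$, and $\partial_\nu c=0$ on $\Gamma_D\cap\Gamma_N$.*

This answers the questions of [5, 6] for smooth coefficients and sets in contact.

**Corollary 2.** *Suppose that the sets are in contact and the data agree.*

*(a) If $n\ge3$ and $V_1=V_2=-\lambda$, then $\Phi^*g_2=g_1^c$, where*
$$\Delta_{g_1}c+\lambda\big(c-c^{(n+2)/(n-2)}\big)=0.$$
*Moreover $c\equiv1$ if the sets overlap, or if $\lambda=0$ and their union is dense in $\partial M$.*

*(b) If $n\ge3$ and $g_1,g_2$ are conformal, then $\Phi=\mathrm{id}$.*

*(c) If $n\ge2$ and $g_1=g_2$, with $M$ orientable when $n=2$, then $V_1=V_2$.*

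The first step recovers the unmeasured part of the DN map.

**Theorem 3.** *Let $n\ge2$. Suppose that the sets are in contact and the data agree, and let $\Gamma$ be the cone in the definition of contact. There is $s\in C^\infty(\Gamma)$ such that $(\Lambda_1f-\Lambda_2f)|_\Gamma=sf$ for all $f\in C_c^\infty(\Gamma)$.*

Contact cannot be replaced by closeness.

**Theorem 4.** *Let $M$ be the closed unit ball of $\mathbb R^n$, $n\ge2$, and let $\Gamma_D,\Gamma_N$ lie in disjoint closed spherical caps. There is a one-parameter family with the same data in each of the following classes:*

*(a) distinct smooth potentials, for the Euclidean metric;*

*(b) distinct smooth scalar conductivities equal to $1$ on $\partial M$;*

*(c) for $n\ge3$ and any given frequency, smooth metrics no two of which are related as in Theorem 1.*

Part (a) answers the question of Kenig and Salo negatively. Together with Corollary 2, it shows that *two caps on the sphere determine all smooth potentials in the ball if and only if their closures meet.* We do not treat rough coefficients, or generic uniqueness across a gap.

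Theorem 1 is consistent with the examples of [7], which concern uniqueness modulo diffeomorphisms alone.

### Method and credit

Theorem 3 comes from a hidden quasianalyticity: the difference of the two DN kernels is locally the current of a solution, so it cannot vanish to infinite order without vanishing.

The theorem of [17] does not then give Theorem 1, even when $V_j=0$, because removing $s$ introduces a potential. We therefore prove local uniqueness for a metric and a potential together, which appears to be new even for full data.

For this we follow the strategy of [17]. We continue a mixed Green kernel towards the diagonal, use it to transfer solutions, and enlarge a matched region. No result of [17] or [18] is assumed. Our central estimate is different. It is an ultrahyperbolic multiplier identity, of the Pestov–Amirov kind, in a negatively curved conformal metric. A finite-type argument for first moments appears in [18], and we use one for moments of high order. Lemma 2.2 combines quantitative Runge duality [19] with the idea of the cross theorem [20]. Identifying points through solutions follows [14].

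## 2. Quantitative unique continuation

We use two standard facts about $\operatorname{div}(a\nabla v)+qv=0$, where $a$ is real, symmetric, uniformly elliptic and Lipschitz, and $q$ is bounded.

**(U1) Propagation of smallness [1].** On a compact subset of a connected domain $\Omega$,
$$|v|\le C\eta^\theta\|v\|_{L^2(\Omega)}^{1-\theta}.$$
Here $\eta$ is the $L^2$ norm of $v$ on an interior ball, or of its current on a ball compactly contained in a smooth boundary portion where $v=0$. The constants $C$ and $\theta\in(0,1)$ depend only on the geometry and the coefficient bounds.

**(U2) Almost monotonicity of the doubling index [8].** Suppose $q=0$, $a(0)=I$ and $v\not\equiv0$. Put $\|v\|_r=\|v\|_{L^2(B_r)}$ and $\omega(r)=\log(\|v\|_{2r}/\|v\|_r)$. Then $\omega(r)\le C(\omega(r')+1)$ whenever $2r\le r'\le r_0$ and $B_{2r'}$ lies in the domain. The constants $C,r_0$ depend only on the coefficient bounds. In particular, $v$ has finite order of vanishing.

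Both facts apply to $Pv=0$ up to a boundary portion where $v=0$. To see this, divide by a positive local solution to remove the potential, and reflect oddly in boundary normal coordinates. The coefficient matrix is block diagonal, so its reflection is Lipschitz. For smooth coefficients, elliptic regularity allows derivatives of $v$ on the left of (U1).

**Lemma 2.1.** *In the setting of (U2), let $v$ be a solution in $B_R$, $R\le r_0$, with $\|v\|_r\le\eta^{\theta_0}\|v\|_{2r}^{1-\theta_0}$. For large $R/r$,*
$$\|v\|_r\le C\eta^{\theta'}\|v\|_R^{1-\theta'},$$
*where $\theta'$ is independent of $v$ and $\theta'\to1$ as $R/r\to\infty$ with $\theta_0$ fixed.*

*Proof.* Let $2^{k+1}r\le R$. Summing (U2) over $r'=2r,\dots,2^kr$ gives
$$\|v\|_{2r}\le C\|v\|_r^{1-\delta}\|v\|_R^\delta,\qquad \delta=C/k.$$
Substitution gives the claim with $\theta'=\theta_0/(\theta_0+\delta(1-\theta_0))$. ∎

**Lemma 2.2.** *Let $X,Y$ be normed spaces and $\mathcal A,\mathcal B$ real Hilbert spaces. Let*
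$$\mathcal B\xrightarrow{S}X\xrightarrow{\alpha}\mathcal A,\qquad \mathcal A\xrightarrow{S'}Y\xrightarrow{\beta}\mathcal B$$
*be bounded linear maps with $(\alpha S)^*=\beta S'$. Suppose that a linear functional $\ell$ on $X$ and a seminorm $|\cdot|_*$ on $Y$ satisfy*
$$|\ell(u)|\le C\|\alpha u\|^\theta\|u\|^{1-\theta},\qquad |v|_*\le C\|\beta v\|^{\theta'}\|v\|^{1-\theta'},$$
*with $\theta,\theta'\in(0,1)$ and $\theta+\theta'>1$. Then there is a sequence $v_k\in Y$, Cauchy for $|\cdot|_*$, such that $\beta v_k\to\ell\circ S$ in $\mathcal B=\mathcal B^*$. The numbers $|v_k|_*$ are bounded in terms of the constants in the hypotheses.*

*Proof.* We have $|\ell(u)|\le C(2^{k(1-\theta)}\|\alpha u\|+2^{-k\theta}\|u\|)$. By Hahn–Banach there is $f_k\in\mathcal A$ with
$$\|f_k\|\le C2^{k(1-\theta)},\qquad \|\ell-\alpha^*f_k\|\le C2^{-k\theta}.$$
Put $v_k=S'f_k$. Then $\|v_k\|\le C2^{k(1-\theta)}$ and $\|\beta v_k-\ell\circ S\|\le C2^{-k\theta}$. Hence $|v_{k+1}-v_k|_*\le C2^{-k(\theta+\theta'-1)}$. ∎

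## 3. Proof of Theorem 3

The kernel $k_j$ of $\Lambda_j$ with respect to $\sigma$ is symmetric, and smooth off the diagonal. Name the two sets $A$ and $B$, with $\Gamma\subset B$. Then $k=k_1-k_2$ vanishes on $A\times B$ and on $B\times A$.

**Lemma 3.1.** *Let $y_0$ be the vertex of a cone contained in $B$, and let $z\in\partial M\setminus\{y_0\}$. If $k(z,\cdot)$ vanishes to infinite order at $y_0$, then it vanishes on $B$ near $y_0$.*

*Proof.* Let $D_r$ denote the coordinate half-balls at $y_0$ used for reflection, including their flat faces. Choose $D=D_R$ and a nonempty open $A_0\subset A$ so that $\overline D$ misses $\overline{A_0}\cup\{z\}$ and $M\setminus\overline D$ is connected. Put $B_0=B\cap D_{R/2}$.

Let $X$ consist of the smooth square-integrable $P_1$-solutions on $M\setminus\overline D$ that vanish on $\partial M$. Define $Y$ in the same way for $P_2$ on $D$. Both have the $L^2$ norm. Take $\mathcal A=L^2(A_0)$, $\mathcal B=L^2(B_0)$ and
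$$Sh=u_1^h,\quad \alpha u=\mathcal N_1u|_{A_0},\quad S'f=u_2^f,\quad \beta v=\mathcal N_2v|_{B_0}.$$
These maps are bounded by elliptic regularity and the smoothness of the Poisson kernel off the diagonal. Equality of the data gives $(\alpha S)^*=\beta S'$.

By (U1), the functional $\ell(u)=\mathcal N_1u(z)$ satisfies the hypothesis of Lemma 2.2 for some $\theta>0$. Also $\ell\circ S=k_1(z,\cdot)|_{B_0}$.

For small $r$, the set $B\cap D_r$ contains a boundary ball of radius comparable to $r$. Rescaling (U1) gives
$$\|v\|_{L^2(D_r)}\le C_r\|\beta v\|^{\theta_0}\|v\|_{L^2(D_{2r})}^{1-\theta_0},$$
with $\theta_0$ independent of $r$. By Lemma 2.1 we can fix $r$ so small that $|v|_*=\|v\|_{L^2(D_r)}$ satisfies the other hypothesis of Lemma 2.2 with $\theta'>1-\theta$.

The limit given by Lemma 2.2 is a smooth $P_2$-solution $v$ on $D_r$. It vanishes on $\partial M$, and $\mathcal N_2v=k_1(z,\cdot)$ on $B\cap D_r$. Subtract the $P_2$-Poisson kernel with pole $z$. The result is a solution $w$ with
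$$w=0\ \text{ on }\partial M\cap D_r,\qquad \mathcal N_2w=k(z,\cdot)\ \text{ on }B\cap D_r.$$
Since $y_0\in\overline B$, the smooth function $\mathcal N_2w$ vanishes to infinite order at $y_0$. By the equation, so does $w$. Thus $w=0$ by (U2). ∎

Fix $z\in\Gamma$. The function $k(z,\cdot)$ vanishes on $A$, and hence to infinite order at $p\in\overline A$. By the lemma, it vanishes on $\Gamma$ near $p$.

The lemma also applies at every $y_0\in\Gamma\setminus\{z\}$. So the set where $k(z,\cdot)$ vanishes to infinite order is open and closed in $\Gamma\setminus\{z\}$. For $n\ge3$ it is therefore all of $\Gamma\setminus\{z\}$. For $n=2$ it contains the interval between $p$ and $z$, and symmetry of $k$ covers the remaining pairs.

Thus $k=0$ off the diagonal of $\Gamma\times\Gamma$, and $\Lambda_1-\Lambda_2$ is a differential operator of order at most one on $\Gamma$. It is real and symmetric, so it has order zero. ∎

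## 4. Extension of bisolutions

Let $L_1$ and $L_2$ be second-order elliptic operators with smooth real coefficients, acting in $x\in\mathbb R^n$ and $y\in\mathbb R^n$ respectively, with $n\ge3$. A *bisolution* is a function $K(x,y)$ with $L_1K=L_2K=0$. Since $L_1+L_2$ is elliptic, bisolutions are smooth and have the unique continuation property.

Choose metrics conformal to those defined by the principal parts, and use their product. A real function $\psi$ satisfies **condition (P)** at a point if $a=\nabla_x\psi$ and $b=\nabla_y\psi$ are nonzero and
$$\operatorname{Hess}\psi(Z,Z)+\operatorname{Hess}\psi(Z',Z')>0,\qquad Z=\Big(\frac a{|a|^2},-\frac b{|b|^2}\Big),\quad Z'=\Big(\frac e{|a|},\frac f{|b|}\Big),$$
for all unit vectors $e\perp a$ and $f\perp b$. The following lemma is an analogue of Lewy's extension theorem.

**Lemma 4.1.** *If (P) holds at $z_0$, every bisolution $K$ defined near $z_0$ on $\{\psi>\psi(z_0)\}$ extends to a ball about $z_0$. The extension is bounded by $C\sup|K|$. For a fixed initial neighbourhood, the radius and $C$ are uniform over $C^\infty$-compact families of operators, metrics, weights and points satisfying (P).*

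*Proof. Separating the weight.* Multiply each $L_j$ by a positive function, rescale each factor, and use normal coordinates $z=(x,y)$. We may then assume
$$\psi=x_n+y_n+\tfrac12Q(z)+O(|z|^3),\qquad Z=(e_n,-e_n).$$
Write $x',y'$ for the first $n-1$ components. By Brickman's theorem [2], two real quadratic forms map a sphere in a space of dimension at least three onto a convex set. Thus
$$\{(|x'|^2-|y'|^2,\ Q(x',y')):\ |x'|^2+|y'|^2=2\}$$
is compact and convex. By (P) it misses the ray $\{0\}\times(-\infty,-Q(Z)]$, and its first coordinate takes both signs. A separating line gives numbers $\alpha,\beta$ with
$$Q(x',y')\ge\alpha|x'|^2+\beta|y'|^2,\qquad \alpha+\beta+Q(Z)>0.$$
Write $Q(Z)=\alpha'+\beta'$ with $\alpha+\alpha'>0$ and $\beta+\beta'>0$. On the hyperplane $x_n+y_n=0$ we have
$$Q(z)=Q(x',y')+2x_n\,v\cdot x'+2y_n\,v'\cdot y'+\alpha'x_n^2+\beta'y_n^2$$
for suitable vectors $v,v'$. For small $\kappa>0$ put
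$$\varphi_1(x)=x_n+\tfrac12\big(\alpha|x'|^2+2x_n\,v\cdot x'+\alpha'x_n^2\big)-\kappa|x|^2 .$$
Define $\varphi_2(y)$ likewise with $\beta,v',\beta'$, and let $\varphi=\varphi_1+\varphi_2$. Near $0$,
$$\psi\ge\varphi+\tfrac\kappa2|z|^2-C|\varphi||z|.$$
So for small $r$ we have $\psi>0$ on $\{\varphi\ge-\kappa|z|^2/4,\ 0<|z|\le r\}$.

At $0$, $\operatorname{Hess}\varphi_j(e_n,e_n)+\operatorname{Hess}\varphi_j(e,e)>0$ for every unit $e\perp e_n$. This is Hörmander's condition for the Carleman estimate [10, Chapter VIII]. For small $r$ and large $\tau$, that estimate implies
$$\|e^{\tau\varphi_j}u\|_{L^2}\le\|e^{\tau\varphi_j}L_ju\|_{L^2},\qquad u\in H_0^2(B_r). \tag{4.1}$$

*Constructing the extension.* Put $\delta=\kappa r^2/200$. Choose a smooth $\zeta$, supported in $\{\psi>0\}$, that equals one near
$$\{\varphi\ge\delta,\ |z|\le r\}\cup\{\varphi\ge-2\delta,\ r/4\le|z|\le r\}.$$
Choose $\chi\in C_c^\infty(\{|z|<r\})$ equal to one for $|z|\le r/2$. Put
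$$F_j=\chi L_j(\zeta K),\qquad F=L_2F_1-L_1F_2.$$
Then $F_j$ is supported in $\{\varphi\le\delta\}$ and $F$ in $\{\varphi\le-2\delta\}$. Let $\|\cdot\|_\tau$ be the norm of $L^2(B_r\times B_r,e^{2\tau\varphi}dz)$, so that $\|F\|_\tau\le Ce^{-2\delta\tau}$.

By (4.1), $L_1H_0^2(B_r)$ is closed in $L^2(B_r,e^{2\tau\varphi_1}dx)$. Let $\Pi$ project onto its orthogonal complement, and put $J=L_1^{-1}(1-\Pi)$. Both operators have norm at most one. They act only in $x$, so they commute with $L_2$.

For $U_\tau=JF_1$ we get
$$L_2U_\tau=F_2+JF,\qquad L_1U_\tau=F_1-\Pi F_1,\qquad L_2\Pi F_1=\Pi F.$$
The function $\Pi F_1$ has compact support in $y$, so (4.1) gives $\|\Pi F_1\|_\tau\le\|F\|_\tau$. Hence $\|L_jU_\tau-F_j\|_\tau\le Ce^{-2\delta\tau}$ for both $j$. Applying (4.1) in $x$ gives
$$\|U_{\tau+1}-U_\tau\|_\tau\le Ce^{-2\delta\tau}.$$

As $\tau\to\infty$ through the integers, $U_\tau$ therefore converges in $L^2(\{\varphi>-\delta\})$ to a function $U$ with $L_jU=F_j$. Since $\|U_\tau\|_\tau\le Ce^{\delta\tau}$, we have $U=0$ on $\{\varphi>\delta\}$.

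Thus $\zeta K-U$ is a bisolution on $\{\varphi>-\delta,\ |z|<r/2\}$ that equals $K$ where $\varphi>\delta$. By unique continuation it equals $K$ on $\{\varphi>0\}$, and then on $\{\psi>0\}$ near $0$. All the choices and bounds are locally uniform in the data. ∎

**Lemma 4.2.** *Let $\psi>t_0$ be smooth on an open set $\mathcal O$, and let $K$ be a bisolution on an open subset $\mathcal U$. Suppose that, for each $t>t_0$, the set $Z_t=\{\psi\ge t\}\setminus\mathcal U$ is compact, (P) holds on it, and $\mathcal U\cap\{\psi>t\}$ is connected or empty. Then $K$ extends to $\mathcal O$.*

*For a compact family of operators, if $K$ is uniformly bounded on the part of $\mathcal U$ in each compact subset of $\mathcal O$, then the extensions are locally uniformly bounded.*

*Proof.* Fix $t_0<t_1<t_2$ and put $Z=Z_{t_1}$. Choose $\eta>0$ so that the closed $4\eta$-neighbourhood of $Z$ lies in $\mathcal O$ and (P) holds there. Suppose $K$ has been extended to $\{\psi>t\}$ for some $t\ge t_2$. This is trivially so for $t\ge\max_Z\psi$.

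Apply Lemma 4.1 at the points of $\{\psi=t\}$ within $3\eta$ of $Z$. It gives extensions to balls of a fixed radius. If two of the concentric balls of one quarter that radius meet, the intersection of the large balls is convex and meets $\{\psi>t\}$. So the extensions on the small balls agree.

For a fixed small $\delta<t_2-t_1$, these balls cover the points of $\{t-\delta<\psi\le t\}$ within $2\eta$ of $Z$. Those at distance between $\eta$ and $2\eta$ are joined to $\{\psi>t\}$ by short gradient lines in $\mathcal U$, so the new function equals $K$ near them. Gluing gives a bisolution on $\{\psi>t-\delta\}$. By connectedness it equals $K$ throughout $\mathcal U\cap\{\psi>t-\delta\}$.

Finitely many steps reach $t_2$, and each multiplies the bound by a fixed constant. ∎

Our weights will be distance functions $d(x,y)$. Suppose the sectional curvature along the minimizing geodesic is at most $-\kappa<0$, with $\kappa d^2\le1$. Let $\xi^\perp,\eta^\perp$ denote components normal to the geodesic, and let $J$ be the Jacobi field with these end values. The second variation formula and the trace inequality on $[0,d]$ give
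$$\operatorname{Hess}d\big((\xi,\eta),(\xi,\eta)\big)\ge\int_0^d\big(|J'|^2+\kappa|J|^2\big)\ge C^{-1}\kappa d\,\big(|\xi^\perp|^2+|\eta^\perp|^2\big). \tag{4.2}$$
In particular, $d$ satisfies (P).

## 5. Local continuation of the metric

**Proposition 5.1.** *Let $g_1,g_2$ be smooth metrics near $0\in\mathbb R^n$, $n\ge3$, for which the coordinate functions are harmonic. Let $G_j$ be symmetric fundamental solutions of $-\Delta_{g_j}$ satisfying $|\partial^\gamma G_j|\le C_\gamma|x-y|^{2-n-|\gamma|}$. Let $W$ be an open ball with $0\in\partial W$. If $g_1=g_2$ on $W$ and $G_1=G_2$ on $W\times W$, then $g_1=g_2$ near $0$.*

After a linear change of variables, $g_j(0)=I$ and the inner normal of $W$ at $0$ is $-e_n$. Replace $g_j(x)$ by $g_j(\varepsilon x)$, and $G_j$ by $\varepsilon^{n-2}G_j(\varepsilon x,\varepsilon y)$. As $\varepsilon\to0$, the metrics tend smoothly to $I$ on bounded sets, and the bounds on $G_j$ are uniform. The dilated set $W$ eventually contains each bounded subset of $W_0=\{x_n<-1/4\}$.

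In harmonic coordinates, the Laplace equations are $L_ju=0$, where
$$L_j=a_j^{ik}\partial_i\partial_k,\qquad a_j=g_j^{-1}/g_j^{nn}.$$
Write $g=g_2$, $G=G_2$ and $E=L_1-L_2$. Off the diagonal, define a bisolution by
$$K(x,y)=G_2(x,y)\ \text{ if }x\in W_0,\qquad K(x,y)=G_1(x,y)\ \text{ if }y\in W_0.$$

### 5.1. Extension to a fixed distance from the diagonal

**Lemma 5.2.** *Fix $R,\eta>0$. For small $\varepsilon$, $K$ extends to $\{|x|,|y|<R,\ |x-y|>\eta\}$, and $K-G\to0$ there with all derivatives as $\varepsilon\to0$.*

*Proof.* Let $\mathbb H$ be the complement in $\mathbb R^n\cup\{\infty\}$ of the closed ball of radius $1/2$ about $-e_n$. Give it its conformal hyperbolic metric, with distance $\psi$. Choose $t_0>0$ so that $\psi>t_0$ at the points of the required set with $x,y\notin W_0$. Choose $s\ge R+2$ so that $\{|x|\ge s\}\cup\{\infty\}$ has hyperbolic diameter less than $t_0$.

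We first extend $K$ to $\{R'<|x|<2R'\}\times B_s$, for a large fixed $R'$. Apply Lemma 2.2 with $X$ the $L_1$-solutions on $\{R'/2<|x|<3R'\}$ and $Y$ the $L_2$-solutions on $B_{R'/4}$, both with $L^2$ norms. Let $\alpha$ be restriction to a ball of radius $R'/4$ in $W_0\cap\{R'<|x|<2R'\}$. Let $\beta$ be restriction to a ball $B'$ of radius $s/4$ in $W_0\cap B_s$. Let $S,S'$ have kernels $G_1,G_2$. Finally, take
$$|v|_*=\sup_{B_s}|v|,\qquad \ell(u)=\int u\phi,$$
where $\phi$ is supported in $\{R'<|x|<2R'\}$ and $\|\phi\|_{L^1}\le1$.

By scaling, the exponent $\theta$ from (U1) is independent of $R'$. By (U1) and Lemma 2.1, $\theta'>1-\theta$ for large $R'$. We obtain a uniformly bounded solution $v_\phi$ on $B_s$ that equals $\int\phi(x)G_1(x,\cdot)\,dx$ on $B'$.

By unique continuation, $v_\phi$ is linear in $\phi$, and it vanishes when $\phi=L_1^t\phi'$ for a test function $\phi'$. The kernel of $\phi\mapsto v_\phi$ is therefore a uniformly bounded bisolution. Unique continuation in $y$ shows that it equals $K$ when $x\in W_0$ or $y\in W_0$. The same construction works with $x$ and $y$ exchanged.

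Now let $\mathcal O=\{x,y\in\mathbb H\cap B_{2R'}:\psi>t_0\}$, and let $\mathcal U\subset\mathcal O$ be the union of the four pieces
$$\{x\in W_0\},\quad\{|x|>R',\,|y|<s\},\quad\{y\in W_0\},\quad\{|y|>R',\,|x|<s\}.$$
On $\mathcal O\setminus\mathcal U$ we have $x,y\in\overline B_{R'}\setminus W_0$, by the choice of $s$. So the sets $Z_t$ are compact, and (4.2) gives (P) on them uniformly for small $\varepsilon$.

To check that $\mathcal U\cap\{\psi>t\}$ is connected, fix $x$ in one of the first two pieces. Then $y$ ranges over the complement in $\mathbb H$ of two compact balls, which is connected. We can move $y$ close to $\partial\mathbb H$, inside $W_0$, and then move $x$ to a fixed point of $W_0$. So the first two pieces lie in one component. The same holds for the last two, and the first and third pieces meet.

Lemma 4.2 gives locally uniformly bounded extensions. Every subsequential limit of $K-G$ is harmonic and vanishes for $x\in W_0$, so it is zero. Enlarging $R$ and decreasing $\eta$ gives the stated convergence. ∎

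Move the origin to $-\frac32e_n$. Then $K=G$ and $E=0$ for $x$ near $\overline B_1$, and the original point $0$ lies in $B_2$. We shall prove that $E=0$ on $B_2$.

Let $\rho(x)$ be a positive continuous increasing function of $|x|\le5$, with $\rho\le\rho_0$. Call $K$ **$\rho$-good** if it extends to a bisolution on
$$\{|x|<5,\ |y|<7,\ |x-y|>\rho(x)\}$$
and satisfies $|K|\le\rho(x)^{-n}$ there.

### 5.2. Polynomial bounds imply smallness

**Lemma 5.3.** *Fix $N$, and let $\rho_0$ and $\varepsilon$ be sufficiently small. If $K$ is $\rho$-good, then for $|x|\le4$,*
$$|\partial^\gamma(a_1-a_2)(x)|\le\rho(x)^N\quad(|\gamma|\le2),$$
$$|(K-G)(x,y)|\le\rho(x)^N\quad(|x-y|\ge\rho(x)^{1/2}).$$

*Proof. The transfer operator.* For an $L_2$-solution $u$ near $\overline{B(x,2\rho(x))}$, put
$$Tu(x)=\int_{|y-x|=2\rho(x)}(K\,\partial_\nu u-u\,\partial_\nu K)\,dS_g(y).$$
By Green's formula the sphere can be kept fixed as $x$ varies locally, so $L_1Tu=0$. On $B_1$ we have $Tu=u$. Unique continuation then shows that $T$ fixes affine functions, and that
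$$K(x,y)=T[G(\cdot,y)](x)\qquad(|x-y|>3\rho(x)). \tag{5.1}$$

Fix a large integer $m$. Let $\mathcal V$ be the space of $L_2$-solutions on $B_7$ whose boundary values are harmonic polynomials of degree at most $m+2$. Use the basis corresponding to a fixed basis of these polynomials. It converges smoothly to that basis as $\varepsilon\to0$. For its elements we can compute $T$ on the sphere $|y|=6$, so Lemma 5.2 gives $Tu-u\to0$ in $C^\infty(\overline B_4)$.

Call a multi-index $\alpha$ *reduced* if $\alpha_n\le1$. Since $a_2^{nn}=1$, every differential operator is congruent, modulo left multiples of $L_2$, to a unique operator involving only reduced derivatives. We call this its normal form. The operator $E$ is already in normal form.

The reduced derivatives of order at most $m+2$ at any point are coordinates on the harmonic polynomials of degree at most $m+2$. For small $\varepsilon$, the same holds on $\mathcal V$ at every $x\in\overline B_4$. Let $v_{\alpha,x}$ be the dual basis, and put $\mu_\alpha(x)=Tv_{\alpha,x}(x)$. Affine functions belong to $\mathcal V$, so $\mu_0=1$ and $\mu_\alpha=0$ for $|\alpha|=1$. Set
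$$D=\sum_{2\le|\alpha|\le m,\ \alpha_n\le1}\mu_\alpha\partial^\alpha .$$
The coefficients of $D$ and $E$ vanish on $B_1$ and tend to zero in $C^\infty(\overline B_4)$ as $\varepsilon\to0$.

If $u$ is any solution near $\overline{B(x,2\rho(x))}$, then $u-\sum\partial^\alpha u(x)v_{\alpha,x}$, summed over reduced $|\alpha|\le m$, has zero $m$-jet at $x$. Taylor's formula, the bound on $K$ and the interior gradient estimate give
$$|Tu(x)-u(x)-Du(x)|\le C\rho(x)^{m-n}\|u\|_{C^{m+1}(B(x,2\rho(x)))}. \tag{5.2}$$

*An equation for the coefficients.* Fix $1\le r\le4$ and work on $B_r$. Let $\eta$ be the value of $\rho^{m-n}$ at radius $r$. Let $b$ be the largest supremum norm on $B_r$ of the coefficients of $D$ and $E$. We use the interpolation inequality
$$\|F\|_{C^k}\le C_k\|F\|_{C^0}^{3/4}\|F\|_{C^{4k}}^{1/4}.$$

For $u$ in the basis of $\mathcal V$, (5.2) and $L_1Tu=0$ give $L_1(1+D)u=O(\eta^{3/4})$ in each fixed $C^k$ norm. The same therefore holds for the coefficients of the normal form of $L_1(1+D)$. Now
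$$L_1(1+D)=(1+D)L_2+E+[L_2,D]+ED.$$
Interpolating the last term, we find that
$$\text{the normal form of }E+[L_2,D]\text{ is }O(\eta^{3/4}+b^{3/2})\text{ in each fixed }C^k. \tag{5.3}$$

*The system is of finite type.* Put $\mu_k(x,\xi)=\sum_{|\alpha|=k}\mu_\alpha\xi^\alpha$ and $a(x,\xi)=a_2^{ik}\xi_i\xi_k$. For $2\le k\le m$, the part of order $k+1$ in (5.3) is $\mathcal K\mu_k$ plus linear differential expressions in the $\mu_l$ with $l>k$. Here $\mathcal K\mu$ is the remainder of the Poisson bracket $\{a,\mu\}$ on division by $a$, as a polynomial in $\xi_n$.

For $a=|\xi|^2$, the symbol of $\mathcal K$ at $\zeta\in\mathbb C^n\setminus\{0\}$ is
$$\mu\mapsto2(\zeta\cdot\xi)\mu\pmod{|\xi|^2}.$$
It is injective, because $|\xi|^2$ is irreducible over $\mathbb C$ when $n\ge3$. By the Nullstellensatz, its maximal minors generate all monomials in $\zeta$ of any sufficiently large degree $l$. By Cramer's rule, the derivatives of $\mu$ of order $l$ are then linear combinations of those of $\mathcal K\mu$ of order $l-1$. For small $\varepsilon$ it follows that, pointwise,
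$$|\nabla^l\mu|\le C|\nabla^{l-1}\mathcal K\mu|+C\sum_{j<l}|\nabla^j\mu|.$$
If $\mu=0$ on $B_1$, Gronwall's inequality along rays gives $\|\mu\|_{C^l(B_r)}\le C\|\mathcal K\mu\|_{C^{l-1}(B_r)}$.

Apply this to $\mu_m,\mu_{m-1},\dots,\mu_2$ in turn, and then use the second-order part of (5.3) to bound $E$. The $C^2$ norms of all the coefficients are at most $C(\eta^{3/4}+b^{3/2})$. Since $b\to0$ with $\varepsilon$, the last term can be absorbed. So these norms are at most $C\eta^{3/4}$.

Take $r=|x|$. By (5.1) and (5.2), for $|x-y|\ge\rho^{1/2}$,
$$|K-G|\le C\rho^{3(m-n)/4-(m+n)/2}.$$
Choosing $m$ large and then $\rho_0$ small proves both assertions. ∎

### 5.3. Shrinking the tube

For $t\ge21$ and $0\le r\le5$, define
$$H_t(r)=e^{63}\int_{20}^te^{s(2-r)}\,ds,\qquad \rho_t(x)=\rho_0e^{-H_t(|x|)}.$$
These functions have the following properties.

1. $H_t'\le-20$ and $H_t''\ge20|H_t'|$.
2. $|H_t^{(j)}|\le C_jH_t^{j+1}$, uniformly in $t$.
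3. As $t\to\infty$, $\rho_t$ decreases to zero on $\overline B_2$, and stays bounded below on $\{|x|\ge5/2\}$.

For property 2 when $r\le2$, use $|H_t^{(j)}|\le t^jH_t$ and $t\le CH_t$. When $r>2$, put $t'=\min(t,(r-2)^{-1})$ and use $|H_t^{(j)}|\le C_j(t')^{j+1}$ and $t'\le CH_t$.

**Lemma 5.4.** *Choose $\rho_0$ sufficiently small, and then $\varepsilon$ sufficiently small, independently of $t$. If $K$ is $\rho_t$-good, then it extends to $|x-y|>\rho_t(x)/2$ with the same bound $|K|\le\rho_t(x)^{-n}$.*

*Proof.* Write $\rho=\rho_t=e^{-h}$. We use Lemma 5.3 with a large $N=N(n)$, fixed below. By property 3 and Lemma 5.2, we may assume that $K$ extends, and $K-G=O(\rho^N)$ in $C^2$, on $\{|x|\ge5/2,\ |x-y|>\rho/20\}$. For $|x|\le1$ we have $K=G$. Only $1\le|x|\le5/2$ remains.

Below, $\rho$ is evaluated at $x$ unless indicated otherwise, and $o(1)$ is uniform in $t$ as $\rho_0,\varepsilon\to0$.

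*Geometry.* Put $\hat g=\rho^{-2}g$ on $\{1/4<|x|<5\}$. Its curvature on a plane $\Pi$ is
$$\rho^2\big(\sec_g(\Pi)-\operatorname{tr}_\Pi\operatorname{Hess}_gh-|(\nabla h)_{\Pi^\perp}|_g^2\big).$$
For $r=|x|$ we have $|\operatorname{Hess}_gr|\le5$. By property 1, the two subtracted terms sum to at least $(20|\nabla r|_g^2-10)|H_t'|$. Together with property 2, this gives
$$\sec_{\hat g}\le-\rho^2,\qquad |\mathrm{Rm}|_{\hat g}\le\rho^2h^C,\qquad |\nabla\mathrm{Rm}|_{\hat g}\le\rho^3h^C.$$

From now on, derivatives, norms and measures refer to $\hat g$. Let $d$ be its distance function. We work where $1/2<|x|<4$ and $1/8<d<4\rho^{-1/2}$. Over these distances $\rho$ varies by a factor $1+o(1)$, and after rescaling the metric is close to Euclidean in any fixed $C^k$ norm. Thus $d=(1+o(1))|x-y|/\rho$ and $|\nabla^kd|\le C_kd^{1-k}$. Estimate (4.2) holds with $\kappa=\rho^2/2$.

The usual expansion along the geodesic $\gamma$ from $x$ to $y$ is
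$$\Delta_yd=\frac{n-1}d-\frac d3\operatorname{Ric}(\dot\gamma,\dot\gamma)+O\big(d^2\sup|\nabla\mathrm{Rm}|+d^3\sup|\mathrm{Rm}|^2\big).$$
The same expansion holds for $\Delta_xd$. Subtracting,
$$\Delta_xd-\Delta_yd=o(1)\,\rho^2d. \tag{5.4}$$

*Extension.* Put $\hat K=(\rho(x)\rho(y))^{(n-2)/2}K$, and define $\hat G$ likewise. By conformal covariance the equations become
$$(\Delta_x+q(x)+\mathcal E)\hat K=0,\qquad(\Delta_y+q(y))\hat K=0.$$
Here $|q|\le\rho^2h^C$. The operator $\mathcal E$ is of second order in $x$, and by Lemma 5.3 its coefficients are $O(\rho^N)$ in $C^1$. The kernel $\hat G$ satisfies the same equations without $\mathcal E$.

For $N\ge3$, (4.2) dominates this perturbation, so $d$ satisfies (P). Apply Lemma 4.2 with
$$\mathcal O=\{1/2<|x|<4,\ 1/8<d<3\},$$
and $\mathcal U$ the part where $d>2$, $|x|<1$ or $|x|>5/2$. This extends $K$ to $d>1/8$. It remains to bound the extension uniformly in $t$.

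*Localization.* Let $w=\chi(\hat K-\hat G)$. Here $\chi$ has bounded derivatives and is supported where $1/2<|x|<7/2$ and $d<3\rho^{-1/2}$. It equals one where $3/4\le|x|\le3$ and $d\le2\rho^{-1/2}$.

On the support of $\nabla\chi$, the difference $\hat K-\hat G$ is $O(\rho^N)$ in $C^1$. This follows from the first paragraph of the proof, Lemma 5.3 and interior estimates. Also $\mathcal E\hat G=O(\rho^N)$. Hence, on $d\ge1/4$,
$$F_1=(\Delta_x+q(x)+\mathcal E)w=O(\rho^N),\qquad F_2=(\Delta_y+q(y))w=O(\rho^N).$$
All integrals below are over $d\ge1/4$. For a large constant $\tau=\tau(n)$, put
$$\mathcal I=\int\rho^2\big(d^{\tau+1}|\nabla w|^2+d^{\tau-1}w^2\big),\qquad \mathcal F=\int d^{\tau+1}(F_1^2+F_2^2).$$
We claim that $\mathcal I\le C\mathcal F$. No boundary condition is imposed at $d=1/4$.

*Transverse derivatives.* Let $A_1$ be the principal tensor of $\Delta_x+\mathcal E$. Set
$$\beta=\langle A_1\nabla_xd,\nabla_xd\rangle,\qquad A=A_1\oplus(-\beta I),\qquad X=A\nabla d.$$
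Then $\beta=1+O(\rho^N)$ in $C^1$, and $Xd=0$ exactly. Moreover,
$$\operatorname{div}(A\nabla w)=F_1-\beta F_2+O(\rho^2h^C)|w|+O(\rho^N)|\nabla w|.$$

Multiply by $-d^\tau Xw$ and integrate by parts. The field $X$ is tangent to $\{d=1/4\}$, so the only boundary term is the nonnegative integral of $d^\tau(Xw)^2/|\nabla d|$. Viewing $A$ as a contravariant tensor, we obtain
$$-\int d^\tau Xw\,\operatorname{div}(A\nabla w)\ \ge\ \int\tau d^{\tau-1}(Xw)^2-\frac12\int d^\tau\big(\mathcal L_XA+(\operatorname{div}X)A\big)(\nabla w,\nabla w).$$

When $\mathcal E=0$, $A$ is the inverse of $\hat g\oplus(-\hat g)$, which has the same connection as the product metric. Then $-\frac12(\mathcal L_XA)(\nabla w,\nabla w)=\operatorname{Hess}d(A\nabla w,A\nabla w)$. In general there is an error $O(\rho^N)|\nabla w|^2$. By (5.4), $\operatorname{div}X=o(1)\rho^2d$.

Use (4.2) on the right and Cauchy–Schwarz on the left. Since $d^2\rho^2h^C=o(1)$, this gives
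$$\int d^{\tau-1}(Xw)^2+\int\rho^2d^{\tau+1}\big(|\nabla_x^\perp w|^2+|\nabla_y^\perp w|^2\big)\le o(1)\mathcal I+C\mathcal F. \tag{5.5}$$

*Radial derivatives.* Fix $x$ and let $\partial_d$ be the radial derivative in $y$. Put $k(d)=\int_{1/4}^ds^{\tau+1}ds$, which vanishes on the inner boundary. Rellich's identity gives
$$-\int k\,\partial_dw\,\Delta_yw\,dy=\int\Big[\frac{k'}2\big(|\partial_dw|^2-|\nabla_y^\perp w|^2\big)+O(k/d)|\nabla_yw|^2\Big]dy.$$
Since $k/d\le k'/(\tau+2)$, the error is absorbed for large $\tau$. Integrating $\operatorname{div}_y(d^\tau w^2\nabla_yd)$ and using $\Delta_yd\ge0$ gives Hardy's inequality
$$\int d^{\tau-1}w^2\,dy\le\frac4{\tau^2}\int d^{\tau+1}|\partial_dw|^2\,dy.$$
Its boundary term also has the favourable sign. Since $d^2q=o(1)$, these two estimates yield
$$\int\big(d^{\tau+1}|\partial_dw|^2+d^{\tau-1}w^2\big)dy\le C\int\big(d^{\tau+1}|\nabla_y^\perp w|^2+d^{\tau+3}F_2^2\big)dy. \tag{5.6}$$

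The radial derivative in $x$ equals $Xw+\partial_dw+O(\rho^N)|\nabla w|$. Multiply (5.6) by $\rho(x)^2$, integrate in $x$, and use (5.5) and $\rho d\le1$. We get $\mathcal I\le o(1)\mathcal I+C\mathcal F$, which proves the claim.

*Conclusion.* The volume element is at most $C\rho^{-2n}$ times Lebesgue measure. Taking $N=\tau+n$ gives $\mathcal F\le C$, so $\int\rho^2w^2\le C$. Interior estimates on $\hat g$-balls of fixed radius give $|w|\le C\rho^{-1}$ for $d\ge1/3$. Hence $|K|\le C\rho^{1-n}\le\rho^{-n}$ for $\rho/2<|x-y|\le\rho^{1/2}$. Lemma 5.3 covers larger distances. ∎

*Proof of Proposition 5.1.* By Lemma 5.2, $K$ is $\rho_{21}$-good for small $\varepsilon$. By Lemma 5.4, goodness passes from $\rho_t$ to $\rho_{t'}$ whenever $\rho_t/2\le\rho_{t'}\le\rho_t$. Thus $K$ is $\rho_t$-good for all $t$.

Letting $t\to\infty$ in Lemma 5.3 gives $a_1=a_2$ on $B_2$. So $\sqrt{\det g_2}\,g_2^{-1}=\kappa\sqrt{\det g_1}\,g_1^{-1}$ for a positive function $\kappa$. Both matrices are divergence-free, because the coordinates are harmonic. Hence $\kappa$ is constant, and it equals one on $B_1$. Since $n\ge3$, it follows that $g_1=g_2$ on $B_2$. ∎

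## 6. Proof of Theorem 1

The "if" direction follows from (1.1). Assume now that the data agree.

### Step 1: a common exterior region

By Theorem 3, after shrinking $\Gamma$ we have $\Lambda_1-\Lambda_2=s$ on $\Gamma$, with $s\in C^\infty(\partial M)$. Solve the Cauchy problem formally and apply Borel's lemma. This gives positive functions $c_j$ with
$$c_j|_{\partial M}=1,\qquad \mathcal N_1c_1=s,\qquad \mathcal N_2c_2=0,$$
such that $P_jc_j$ vanishes to infinite order on $\partial M$. Apply these gauge transformations. By (1.1), the DN kernels are unchanged off the diagonal, and the local DN maps on $\Gamma$ now agree. The new potentials vanish to infinite order on $\partial M$, so they do not affect the full symbols.

By Lee and Uhlmann [16], for $n\ge3$ the full symbol of the DN map determines the Taylor series of the metric in boundary normal coordinates. These series therefore agree on $\Gamma$.

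Choose $0\le b\in C_c^\infty(\Gamma)$ with $\Gamma_0=\{b>0\}$ nonempty and connected. In the respective normal coordinates, attach to both manifolds the region $\Omega_0=\{-b(x')<x_n<0\}$, with a common smooth metric and zero potential. Call the resulting compact manifolds $M_1$ and $M_2$. If $b$ is small in $C^\infty$, their Dirichlet problems remain invertible.

Let $u_j^F$ be the Dirichlet solution of $P_ju=F$ on $M_j$, for $F\in C_c^\infty(\Omega_0)$. The trace of $u_1^F$ on $\partial M$ is supported in $\Gamma$. Replace $u_1^F$ inside $M$ by the $P_2$-solution with that trace. The currents match on $\Gamma_0$, so the result is $u_2^F$. Thus the Green functions satisfy $G_1=G_2$ on $\Omega_0\times\Omega_0$.

From now on, sources are supported in a fixed ball $U\Subset\Omega_0$. We need the following independence property.

**(I)** The values and first derivatives of $u_j^F$ at finitely many interior points, together with the values and first tangential derivatives of $\mathcal N_ju_j^F$ at finitely many boundary points, are linearly independent functionals of $F$.

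Indeed, a relation gives a combination of Green functions, Poisson kernels and their first derivatives that vanishes on $U$. By unique continuation it vanishes away from the poles. Its interior singularities and its boundary values then force every coefficient to vanish.

### Step 2: the maximal match

A *match* is a triple $(W,\Phi,c)$, where $W\subset M_1^\circ$ is a connected open set containing $\Omega_0$, and $\Phi:W\to M_2^\circ$ and $c>0$ are smooth. We require (1.2) on $W$, $(\Phi,c)=(\mathrm{id},1)$ on $\Omega_0$, and
$$u_1^F=c\,(u_2^F\circ\Phi)\quad\text{for all }F\in C_c^\infty(U). \tag{6.1}$$
By (I), this identity determines $\Phi$ and $c$ pointwise and makes $\Phi$ injective. So there is a largest match. Unique continuation in $y$ from $U$ gives
$$G_1(x,y)=c(x)c(y)G_2(\Phi x,\Phi y)\qquad(x\ne y\text{ in }W). \tag{6.2}$$

Let $x_k\in W$ satisfy $x_k\to p_1\in M_1$ and $\Phi x_k\to p_2\in M_2$. Put $\ell_j(F)=u_j^F(p_j)$ if $p_j$ is interior, and $\ell_j(F)=\mathcal N_ju_j^F(p_j)$ otherwise. Choose $F_0$ with both $\ell_j(F_0)\ne0$. The ratios
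$$v_j^F=u_j^F/u_j^{F_0}$$
are smooth near $p_j$, up to the boundary, and $v_1^F=v_2^F\circ\Phi$. Hence $\ell_1$ and $\ell_2$ are proportional. By (I), $p_1$ determines $p_2$, so $\Phi$ extends continuously to $\overline W$.

By (I) again, there is $F$ with $dv_j^F(p_j)\ne0$ for both $j$. Conformality gives
$$c^{4/(n-2)}=\frac{|dv_1^F|^2_{g_1}}{|dv_2^F|_{g_2}^2\circ\Phi}.$$
Thus
$$c(x)=\Psi(x,\Phi x), \tag{6.3}$$
with $\Psi$ smooth and positive near $(p_1,p_2)$. Applying (6.1) to $F_0$ shows that $p_1$ is interior if and only if $p_2$ is.

### Step 3: the match is global

Suppose $W\ne M_1^\circ$. Enlarging a coordinate ball inside $W$, we find an interior point $p_1\in\partial W$ at which $W$ contains a tangent ball. Its partner $p_2$ is interior. It does not lie in $\Omega_0$, since (I) would then give $p_1\in\Omega_0$.

Take $u_j^{F_0}>0$ near $p_j$, and use these two solutions as local gauge functions. The potentials become zero. By (6.1) and (6.2), $\Phi$ becomes an isometry that matches the fundamental solutions
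$$\frac{G_j(x,y)}{u_j^{F_0}(x)\,u_j^{F_0}(y)}.$$

By (I), some $n$ of the functions $v_1^F$ are harmonic coordinates at $p_1$. The corresponding functions $v_2^F$ have the same Gram matrix of differentials at $p_2$, so they are harmonic coordinates too. In these coordinates $\Phi$ is the identity, and Proposition 5.1 applies.

The metrics therefore agree in a full neighbourhood. By unique continuation, so do all the pairs $v_1^F,v_2^F$. This enlarges the match, which is a contradiction. Hence $W=M_1^\circ$, and the same construction with the indices exchanged gives the inverse of $\Phi$.

### Step 4: the boundary

Let $p_1,p_2$ be corresponding boundary points. By (I), we can choose $n-1$ sources whose ratios $v=(v^{F_1},\dots,v^{F_{n-1}})$ are boundary coordinates at both points. Put $s_j=u_j^{F_0}$. Then $(v,s_j)$ are coordinates near $p_j$.

The map $\Phi$ preserves $v$, and (6.1) and (6.3) give $s_1=s_2\Psi(v,s_1,s_2)$. By the implicit function theorem, $\Phi$ is smooth up to the boundary. By (6.3), $c$ is smooth and positive there. The same applies to $\Phi^{-1}$. Since $\Phi$ fixes $\Omega_0$, it restricts to a diffeomorphism of $M$, with $(\Phi,c)=(\mathrm{id},1)$ on $\Gamma_0$.

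Undo the preliminary gauge transformations, which were equal to one on $\partial M$. We obtain (1.2). Write $\Phi^*\sigma=J\sigma$ and $m=J/c$. By (1.1),
$$k_1(x,y)=m(x)m(y)k_2(\Phi x,\Phi y)\qquad(x\ne y).$$

Use the names $A,B$ of Section 3, so that $\Gamma_0\subset B$. For $x\in A$ we get $k_2(x,\cdot)=m(x)k_2(\Phi x,\cdot)$ on $\Gamma_0\setminus\{x\}$. The Poisson integral of $\delta_x-m(x)\delta_{\Phi x}$ thus has zero Cauchy data on an open set, and so vanishes. Hence $\Phi=\mathrm{id}$ and $m=1$ on $A$, which gives $c=1$ on $A$.

Repeating the argument with $A$ in place of $\Gamma_0$ gives the same conclusion on $B$. Finally, (1.1) gives $\partial_\nu c=0$ on $A\cap B$. ∎

*Proof of Corollary 2.* The equation in (a) is the second identity of (1.2). If the sets overlap, $c-1$ solves a linear elliptic equation with zero Cauchy data on an open set, so it vanishes. If $\lambda=0$ and the union is dense, $c$ is harmonic with boundary value one.

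For (b), we have $\Phi^*g_1=e^{2\omega}g_1$ for some function $\omega$, and $\Phi$ fixes $\Gamma_D$. There $\omega=0$ and $d\Phi=I$. Equality of the mean curvatures gives $\partial_\nu\omega=0$. So $\Phi$ has the same $2$-jet as the identity on $\Gamma_D$. In dimension at least three, a conformal map of a connected manifold is determined by its $2$-jet at one point.

For $n\ge3$, (c) follows from (b). For $n=2$, the operator $\Lambda_1-\Lambda_2$ has order $-1$, so $s=0$ in Theorem 3. Guillarmou and Tzou [9] proved that the DN map on any open boundary set of a fixed compact Riemann surface determines a $C^{1,\alpha}$ potential. ∎

## 7. Proof of Theorem 4

A Möbius transformation takes the ball to a half-space, and the two caps to the boundary sets $\{|x|\le e^{-a}\}$ and $\{|x|\ge e^a\}\cup\{\infty\}$, for some $a>0$. Put $t=\log|x|$ in that half-space. The ball minus two boundary points is then conformal to $\mathbb R\times S^{n-1}_+$. Regarding $t$ as a function on the ball, the cylinder metric is $|\nabla t|^2dx^2$.

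Choose a nonzero $q\in C_c^\infty((-a/2,a/2))$ with $q\ge0$, and set
$$V_s=|\nabla t|^2q(t-s),\qquad |s|\le a/2.$$
These potentials are distinct and nonnegative. They are smooth on the closed ball, since they vanish near the two poles.

Let $u$ be a Dirichlet solution for $-\Delta+V_s$ whose source is smooth and compactly supported in the interior of $\{t<-a\}$. The function $U=|\nabla t|^{-(n-2)/2}u$ is bounded and solves
$$\Big(-\partial_t^2-\Delta_{S^{n-1}}+\tfrac{(n-2)^2}4+q(t-s)\Big)U=F,$$
with $F$ independent of $s$. Expand in Dirichlet eigenfunctions of the hemisphere. Each coefficient is a bounded solution of
$$-U_k''+(\kappa_k^2+q(t-s))U_k=F_k,\qquad\kappa_k>0.$$

Let $\phi_-^s$ be the homogeneous solution equal to $e^{\kappa_kt}$ for $t<-a$, and $\phi_+^s$ the one equal to $e^{-\kappa_kt}$ for $t>a$. Their Wronskian $w_k^s=(\phi_-^s)'\phi_+^s-\phi_-^s(\phi_+^s)'$ is positive, and
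$$U_k(t)=\frac1{w_k^s}\int e^{-\kappa_k(t-t')}F_k(t')\,dt'\qquad(t>a).$$
Since $\phi_\pm^s(t)=e^{\mp\kappa_ks}\phi_\pm^0(t-s)$, the Wronskian does not depend on $s$. Hence the Green function is independent of $s$ on $\{t<-a\}\times\{t>a\}$. Taking both normal derivatives proves (a).

For (b), solve $(-\Delta+V_s)c_s=0$ with boundary value one. The maximum principle gives $c_s>0$. The conductivity $\gamma_s=c_s^2$ has DN map $\Lambda_{V_s}-\partial_\nu c_s$, so its data on disjoint sets do not depend on $s$. The conductivities are distinct because $V_s=\Delta c_s/c_s$.

For (c), solve
$$(-\Delta+V_s)\tilde c_s=-\lambda\tilde c_s^{(n+2)/(n-2)},\qquad \tilde c_s|_{\partial M}=b.$$
For a small constant $b>0$, the implicit function theorem gives a smooth solution with $\tilde c_s/b$ close to $c_s$, uniformly in $s$. In particular, $\tilde c_s>0$.

Put $g_s=\tilde c_s^{4/(n-2)}dx^2$. The pair $(g_s,-\lambda)$ is a gauge transform of $(dx^2,V_s)$. So $\lambda$ is not a Dirichlet eigenvalue of $-\Delta_{g_s}$, and by (1.1) the data do not depend on $s$.

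If two of these pairs were related as in Theorem 1, $\Phi$ would be a conformal map of the ball fixing an open boundary set, hence the identity. The corresponding potentials $V_s$ would then coincide, which is impossible for distinct parameters. ∎
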